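\documentclass[a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dotp}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde O}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nnz}{\operatorname{nnz}}

\title{Reweighted least squares with few factorizations\\
for non-smooth structured optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Variable projection, iteratively reweighted least squares and interior point
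methods cope with ill-conditioning by solving a new linear system at every
iteration. Splitting methods such as ADMM reuse one factorization, but their speed
depends on the conditioning. We show that both advantages can be obtained together.
For any linear or convex quadratic program with $N$ inequalities, a multiplicative
reweighting scheme halves the duality gap of a well-centered pair with one
factorization, $O(\sqrt N\log N)$ back-solves and $\tO(N^{3/2})$ further
operations. The classical analysis needs $\sqrt N$ factorizations, or $N$ rank-one
corrections of a single one. As a consequence, a linear program with matrix $A$ is
solved to accuracy $\epsilon$ in $\tO(N\nnz(A)\log(1/\epsilon))$ arithmetic
operations. Up to logarithms, this is the cost of conjugate gradients on one linear
system, and for sparse matrices it is below the cost of matrix multiplication. In
the same way, Lasso and total variation problems of size $n$ with fast operators are
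solved in $\tO(n^2)$ operations, and isotropic total variation restoration of an
image with $n$ pixels and a local forward operator in $\tO(n^{3/2})$. The bounds are
for exact arithmetic and involve no condition number.
\end{abstract}

\section{Introduction}

This paper shows that reweighted least squares can reach high accuracy while rarely
refactorizing its matrix. Two mechanisms make this possible. A small step size takes
care of all the variables that stay below a threshold, and a charging argument shows
that very few variables ever cross it. We describe the question first, and then
review what was known about it.

\subsection{The cost of reweighting}

\paragraph{Sparse regularization}
Our motivating problem is
\begin{equation}\label{eq:main}
\min_{u\in\RR^n}\ \Phi(u):=\norm{Lu}_{1,2}+\frac1{2\lambda}\norm{Au-y}^2,
\end{equation}
where $A\in\RR^{m\times n}$, $L\in\RR^{p\times n}$, and $\norm{\cdot}_{1,2}$ sums the
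Euclidean norms over disjoint groups of coordinates. For $\lambda=0$, the second
term stands for the constraint $Au=y$. This model includes the Lasso, basis pursuit
and total variation (TV) restoration.

Poon and Peyr\'e~\cite{PP} over-parameterize~\eqref{eq:main} and eliminate part of
the variables by variable projection (VarPro). The resulting smooth function can be
passed to a quasi-Newton solver, which performs well on ill-conditioned problems and
needs no tuning. Each gradient requires a solve with the matrix
\begin{equation}\label{eq:varpro}
A^\top A+\lambda L^\top\Omega L,
\end{equation}
whose diagonal weights $\Omega$ change at every iteration. Their benchmark, ADMM,
computes one Cholesky factorization and reuses it, but it is sensitive to its
parameter and to the data. The same choice arises throughout convex optimization.
Does a guarantee that is free of conditioning require frequent refactorization?

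\paragraph{Factorizations and back-solves}
We call \emph{factorization} any preprocessing of a linear system, and
\emph{back-solve} its use on one right-hand side. The two costs are usually far
apart. On a planar grid with $n$ nodes, for instance, nested dissection gives
$O(n^{3/2})$ and $O(n\log n)$. For a problem with $N$ inequalities, the work needed
to halve the duality gap is as follows, up to constants. A rank-one correction of a
factorization costs one back-solve.
\begin{center}
\begin{tabular}{lcc}
\toprule
 & factorizations & back-solves\\
\midrule
Path following~\cite{Renegar,KMY} & $\sqrt N$ & $\sqrt N$\\
Path following with partial updating~\cite{Karmarkar,Gonzaga,Vaidya} & $1$ & $N$\\
Theorem~\ref{thm:main} & $1$ & $\sqrt N\log N$\\
\bottomrule
\end{tabular}
\end{center}

\begin{rem}[Model of computation]
We count exact operations on real numbers, including comparisons, square roots,
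$\exp$ and $\log$. The notation $\tO$ hides powers of the logarithm of the
dimensions, and in Section~\ref{sec:sparse} also powers of $\log(1/\epsilon)$.
We make no claim about bit complexity.
\end{rem}

\subsection{Previous works}

\paragraph{Reweighted least squares and splitting}
Linear convergence of iteratively reweighted least squares is known under null space
assumptions~\cite{DDFG}. For arbitrary matrices, the schemes of~\cite{CKMST,CMMP,EV}
solve a number of weighted systems that is polynomial in $1/\epsilon$, and they
change many weights along the way. In the other direction, ADMM~\cite{Boyd} and its
combination with a barrier~\cite{ABIP} keep a fixed matrix. Their bounds depend on
condition measures of the problem.

\paragraph{Interior point methods and partial updating}
Karmarkar~\cite{Karmarkar} observed that a weight needs to be refreshed only when it
has moved by a constant factor. In path following, this leads to $O(N)$ rank-one
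corrections for each halving of the gap~\cite{Gonzaga,Vaidya}. The count is hard to
lower along the central path, where about $t^2$ weights may move within $t$ short
steps, so that $f$ factorizations leave about $N/f$ corrections. Later work on inverse
maintenance performs the corrections more cheaply, by sampling or in
batches~\cite{LS,CLS,vdB}; see~\cite{AJK} for an overview. For square dense linear
programs it essentially reaches the cost $N^\omega$ of matrix multiplication.

\paragraph{Sparse and structured matrices}
These data structures have been adapted to small treewidth~\cite{DLY} and to
separable graphs~\cite{DGLSY}, which gives $\tO(N^{3/2})$ for planar linear programs.
With no structure beyond $\nnz(A)=O(N)$, the bounds we know of are essentially
$N^\omega$, or $N^{5/2}$ if conjugate gradients are run at each step. Block Krylov
methods beat matrix multiplication for sparse linear systems~\cite{EGGSV,PV} and for
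$\ell_p$ regression with fixed $p$~\cite{GPV}, but those results do not reach linear
programming. For isotropic TV on $n$ pixels, interior point methods with nested
dissection take $\tO(n^2)$ operations~\cite{GY}, or $\tO(n^{(1+\omega)/2})$ with fast
matrix multiplication. Denoising can also be done in
$\tO(n^{4/3}\epsilon^{-8/3})$ operations~\cite{CMMP}.

\subsection{Contributions}

The main result is Theorem~\ref{thm:main} in Section~\ref{sec:single}. It gives the
last line of the table for every monotone linear complementarity problem. The
algorithm is deterministic and uses no barrier. Up to logarithms, it has the
iteration count of an interior point method and the amortized iteration cost of ADMM.
Section~\ref{sec:free} combines it with a block Krylov solver. Theorem~\ref{thm:lp}
shows that a linear program is then as cheap, up to logarithms, as conjugate gradients
on one linear system of the same size. This means $\tO(N^2)$ operations when the
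matrix is sparse or has a fast transform. Section~\ref{sec:sparse} returns
to~\eqref{eq:main}. Theorem~\ref{thm:sparse} holds uniformly in $A$, $L$ and
$\lambda$, and Corollary~\ref{cor:tv} gives the $\tO(n^{3/2})$ bound for TV.

\paragraph{Connection with previous works}
Our updates are multiplicative weights~\cite{AHK}, that is, entropic mirror steps of
the kind that~\cite{PP} relates to over-parameterization. Turning a resolvent into a
direction for a primal-dual pair comes from projective splitting~\cite{ES}. Paying for
short steps with a potential is in the spirit of width reduction~\cite{CKMST}.
Learning the troublesome part of a matrix on the fly appears in recent work on matrix
games~\cite{KOS}. The epochs of Section~\ref{sec:cost} are a standard form of lazy
updating, the solver of Section~\ref{sec:krylov} is that of~\cite{EGGSV}, and groups
are handled by the approximation of~\cite{BTN}. The new part is the scheme of
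Section~\ref{sec:scheme} and its analysis.

\section{Reweighting with a single factorization}\label{sec:single}

\textit{Notation:} $x\odot s$ is the pointwise product. Quotients, maxima,
exponentials and inequalities between vectors are also pointwise. We assume $N\ge2$.

\subsection{Complementarity formulation}

Let $\Gg\subset\RR^N\times\RR^N$ be an affine space of dimension $N$ that is monotone:
\begin{equation}\label{eq:mono}
\dotp{x-x'}{s-s'}\ge0\qquad\text{for all }(x,s),(x',s')\in\Gg .
\end{equation}
We look for a nonnegative pair in $\Gg$ whose \emph{gap} $\dotp xs$ is small. The
optimality conditions of linear and convex quadratic programs have this form, and the
gap is then the duality gap. By~\eqref{eq:mono}, the gap is a convex function on $\Gg$.

For weights $w>0$, the map $(x,s)\mapsto x+w\odot s$ is injective on $\Gg$
by~\eqref{eq:mono}, and hence bijective onto $\RR^N$. We denote its inverse by
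\[
\Rr_w(r):=\text{the pair }(x,s)\in\Gg\text{ such that }x+w\odot s=r .
\]
In our applications, evaluating $\Rr_w$ is a weighted least squares problem. A
factorization is a preprocessing for a given $w$, and a back-solve is an evaluation of
$\Rr_w$ for that $w$. Progress is measured by the usual wide neighborhoods
\[
\Nn(\mu):=\bigl\{(x,s)\in\Gg:\ x,s>0,\ \ x\odot s\ge\mu\one,\ \
\dotp xs\le256N\mu\bigr\}.
\]

\begin{thm}[One factorization per halving]\label{thm:main}
Given $\mu>0$ and $(\hat x,\hat s)\in\Nn(\mu)$, a deterministic algorithm computes a
pair in $\Nn(\mu/2)$ using
\begin{itemize}
\item one factorization, at the weights $\hat w=\hat x/\hat s$,
\item $O(\sqrt N\log N)$ back-solves with this factorization,
\item $O(N^{3/2}\log^3N)$ further operations.
\end{itemize}
All constants are absolute.
\end{thm}

The last bound uses matrix inversion with exponent $2.4$~\cite{CW,BH}. With Gaussian
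elimination it becomes $\tO(N^{25/14})$. Applying the theorem
$\lceil\log_2(256/\epsilon)\rceil$ times brings the gap below $\epsilon N\mu$.

\subsection{The reweighting scheme}\label{sec:scheme}

We divide $x$ by $\sqrt{\mu\hat w}$ and multiply $s$ by $\sqrt{\hat w/\mu}$. This
preserves~\eqref{eq:mono} and divides all products $x_js_j$ by $\mu$. We may thus
assume that $\mu=1$, that the factorization evaluates $\Rr_{\one}$, and that
\begin{equation}\label{eq:normal}
\hat x=\hat s=v,\qquad v\ge\one,\qquad\norm v^2\le256N .
\end{equation}
We fix a threshold and a time horizon,
\[
H:=\sqrt N,\qquad\Theta:=16\log N+120 .
\]
The scheme maintains positive vectors $a$ and $b$, which serve as guesses for $x$ and
$s$, and a set $B$ of \emph{marked} coordinates. It starts from $a=b=\one$ and
$B=\emptyset$, and repeats the following steps until the step sizes $\tau$ add up
to $\Theta$.

\begin{enumerate}
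\item \emph{Weights.} Set $\ell_j:=\log\max(a_j,H)-\log\max(b_j,H)$. Choose any
$w_j$ such that $\log w_j$ lies between $0$ and $\ell_j$, and
$|\log w_j-\ell_j|\le2$.
\item \emph{Least squares.} Compute $(x,s):=\Rr_w(\max(a,w\odot b))$.
\item \emph{Step size.} Set
\[
(x_j^\circ,s_j^\circ,h_j):=
\begin{cases}(6,\,0,\,a_j/w_j)&\text{if }a_j\ge b_j,\\
(0,\,6,\,b_jw_j)&\text{otherwise.}\end{cases}
\]
Let $\tau$ be the largest number that exceeds neither $1/(100H)$ nor the remaining
time, and that satisfies, for all $j$,
\begin{equation}\label{eq:step}
\tau(s_j^\circ-s_j)\le1,\qquad\tau(x_j^\circ-x_j)\le1,\qquad4\tau h_j\le1 .
\end{equation}
\item \emph{Update.} Replace $a$ and $b$ by
\[
a^+:=a\odot e^{\tau(s^\circ-s)},\qquad b^+:=b\odot e^{\tau(x^\circ-x)} .
\]
\item \emph{Marking.} For each $j\notin B$ with $\max(a_j,b_j)>H$, add $j$ to $B$ and
halve both $a_j$ and $b_j$.
\end{enumerate}
Let $(\bar x,\bar s)$ be the average of the pairs $(x,s)$, weighted by the step sizes.
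The output is $\frac34(\bar x,\bar s)+\frac14(v,v)$.

An unmarked coordinate has $\ell_j=0$, and so $w_j=1$. The system of Step~2 therefore
differs from the factorized one only on $B$.

\begin{rem}[Role of the halving]
The pairs $(x,s)$ need not be nonnegative. A negative $s_j$ increases $a_j$, so that a
bound on $a$ makes $s$ nearly nonnegative on average. We will bound the mass
$\sum_j(a_j+b_j)$ by $O(N\log N)$. This limits the number of coordinates above $H$ at
any one time, but not the number that ever exceed $H$. Step~5 takes care of the latter.
Each marking destroys a mass of at least $H/2$, while it changes $\log a_j$ and
$\log b_j$ by only a constant, and only once.
\end{rem}

\begin{prop}\label{prop:scheme}
The scheme stops after $O(\sqrt N\log N)$ iterations, marks $O(\sqrt N\log N)$
coordinates, and returns a pair in $\Nn(1/2)$. Moreover, if $\ell^+$ denotes the value
of $\ell$ at the end of an iteration, then
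\begin{equation}\label{eq:stable}
\sum_{\text{iterations}}\norm{\ell^+-\ell}^2=O(\sqrt N\log N).
\end{equation}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:scheme}}

We begin with three lemmas on one coordinate during one iteration. The scheme is
unchanged if $(a_j,x_j,w_j)$ is exchanged with $(b_j,s_j,1/w_j)$. In their proofs we
therefore assume $a_j\ge b_j$ and drop the index $j$. Step~1 then gives
\[
1\le w\le\frac{\max(a,H)}{\max(b,H)}\le\frac ab,
\qquad w\ge e^{-2}\,\frac{\max(a,H)}{\max(b,H)} .
\]
Since $h=a/w$, it follows that
\begin{equation}\label{eq:basic}
x+ws=a,\qquad b\le h\le a,\qquad h\le e^2\max(b,H),\qquad wH\le\max(a,H).
\end{equation}
We write $q:=ws^2$ and define the \emph{dissipation} of the coordinate by
\[
d:=\frac{\tau q}{12}+\max(b-b^+,0)\ \ge0 .
\]
For a coordinate with $a_j<b_j$, $d_j$ is defined by the symmetric formula.

\begin{lem}[Change of mass]\label{lem:mass}
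One has $(a_j^++b_j^+)-(a_j+b_j)\le\tau(72-x_js_j)-d_j$.
\end{lem}

\begin{proof}
We have $e^t-1\le t+t^2$ for $t\le1$. By~\eqref{eq:step}, $-\tau s\le1$ and
$\tau a=\tau hw\le w/4$. Together with $as=xs+q$, this gives
\[
a^+-a\le-\tau as+\tau^2as^2\le-\tau xs-\tfrac34\tau q .
\]
If $x\ge6$, then $b^+\le b$ and the claim follows.

If $x<6$, we use $e^t-1\le2t$ on $[0,1]$ and $b\le h$ to get
$b^+-b\le2\tau h(6-x)$. Now $x=wh-ws$, $2hs\le\frac32h^2+\frac23s^2$ and $w\ge1$.
Hence
\[
2h(6-x)=12h-2wh^2+2whs\le12h-\tfrac12h^2+\tfrac23q\le72+\tfrac23q .
\]
In this case $d=\tau q/12$, so that
\begin{equation}\label{eq:grow}
b^+-b\le72\tau+\tfrac23\tau q=72\tau+8d .
\end{equation}
Adding the bounds on $a^+-a$ and $b^+-b$ proves the claim.
\end{proof}

\begin{lem}[Short steps dissipate]\label{lem:short}
If one of the inequalities~\eqref{eq:step} is an equality for the coordinate $j$, then
$d_j\ge H/24$.
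\end{lem}

\begin{proof}
Recall that $1/\tau\ge100H$ and $H\ge1$. There are three cases.

Suppose that $-\tau s=1$. Then $\tau q=w|s|\ge100H$.

Suppose that $\tau(6-x)=1$. Then $x\le-94H$, and so $\tau|x|\ge1/2$.
By~\eqref{eq:basic}, $ws=a+|x|\ge\max(a,H)\ge wH$. Thus $s\ge H$, and
$\tau q=\tau(a+|x|)s\ge H/2$.

Suppose that $4\tau h=1$. Then $h\ge25H$, and~\eqref{eq:basic} forces $b\ge3H$. If
$x\ge a/2$, then $x-6\ge h/4$, and
\[
b-b^+\ge b(1-e^{-1/16})\ge H/6 .
\]
If $x<a/2$, then $ws>a/2$ and $s>h/2$. Hence $\tau q\ge\tau ah/4=a/16\ge H$.
\end{proof}

\begin{lem}[Motion of the weights]\label{lem:motion}
If $j$ is marked at the start of an iteration, then
$(\ell_j^+-\ell_j)^2\le(18d_j+144\tau)/H$.
\end{lem}

\begin{proof}
Step~5 does not act on $j$. Let $\delta_a$ and $\delta_b$ be the changes of
$\log\max(a,H)$ and $\log\max(b,H)$. First,
\[
\delta_a^2\le\tau^2s^2\le\frac{\tau q}{100H}\le\frac dH .
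\]
If $b^+\le b$, we apply $(\log t)^2\le t-1$ to $t=\max(b,H)/\max(b^+,H)\ge1$. This
gives $\delta_b^2\le(b-b^+)/H\le d/H$. If $b^+>b$, then $0\le\delta_b\le1$
by~\eqref{eq:step}, and~\eqref{eq:grow} gives
\[
\delta_b^2\le\delta_b\le\frac{b^+-b}H\le\frac{72\tau+8d}H .
\]
We conclude with $(\ell^+-\ell)^2\le2\delta_a^2+2\delta_b^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scheme}]
Consider the state after any number of complete iterations. Let
$M:=\sum_j(a_j+b_j)$, and let $\mathcal D$ be the sum of all the dissipations so far.
Sums without an index run over these iterations, so $\sum\tau\le\Theta$.

\paragraph{Step 1: the budget}
Each marking removes a mass of at least $H/2$. Summing Lemma~\ref{lem:mass} gives
\begin{equation}\label{eq:mass}
M+\mathcal D+\tfrac12H|B|\le2N+72N\Theta-\sum\tau\dotp xs .
\end{equation}
Each coordinate is halved at most once, so Step~4 implies
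\begin{equation}\label{eq:logs}
\sum\tau(s_j^\circ-s_j)\le\log(2a_j),\qquad
\sum\tau(x_j^\circ-x_j)\le\log(2b_j).
\end{equation}
By~\eqref{eq:mono} applied to $(x,s)$ and $(v,v)$, we have
$-\dotp xs\le\norm v^2-\dotp v{x+s}$. Since $x^\circ,s^\circ\ge0$, it follows
from~\eqref{eq:logs} that
\[
-\sum\tau\dotp xs\le\Theta\norm v^2+\sum_jv_j\bigl(\log(2a_j)+\log(2b_j)\bigr).
\]
For $t>0$,
\[
v_j\log(2t)=v_j\log\frac t{2v_j}+v_j\log(4v_j)
\le\frac t2+v_j\bigl(\log(4v_j)-1\bigr)\le\frac t2+v_j^2 .
\]
We insert these bounds in~\eqref{eq:mass} and use~\eqref{eq:normal} to obtain
\begin{equation}\label{eq:budget}
\tfrac12M+\mathcal D+\tfrac12H|B|\le2N+72N\Theta+256N(\Theta+2)\le400N\Theta .
\end{equation}

\paragraph{Step 2: the counts}
By~\eqref{eq:budget}, $|B|\le800\sqrt N\,\Theta$. At most $100H\Theta$ iterations
have $\tau=1/(100H)$, and at most one is limited by the remaining time. Every other
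iteration dissipates at least $H/24$ by Lemma~\ref{lem:short}, so there are at most
$9600\sqrt N\,\Theta$ of them. In particular the scheme stops.

An unmarked coordinate keeps $\ell_j=0$ until the iteration that marks it. At the end
of that iteration $|\ell_j^+|\le1$, by~\eqref{eq:step}. With Lemma~\ref{lem:motion},
the sum in~\eqref{eq:stable} is therefore at most
\[
|B|+\frac{18\mathcal D+144N\Theta}H=O(\sqrt N\,\Theta).
\]

\paragraph{Step 3: the output}
At the end, $\sum\tau=\Theta$. Since $\Theta\le136N$, the bound~\eqref{eq:budget}
gives
\[
2a_j,\ 2b_j\le1600N\Theta\le e^{15}N^2=e^{\Theta/8}.
\]
Let $\bar x^\circ$ and $\bar s^\circ$ be the weighted averages of $x^\circ$ and
$s^\circ$. They are nonnegative, and their sum is $6\cdot\one$. By~\eqref{eq:logs},
$\bar x\ge\bar x^\circ-\frac18\one$ and $\bar s\ge\bar s^\circ-\frac18\one$. The
output $(x',s')$ belongs to $\Gg$, and since $v\ge\one$ it satisfies
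\[
x_j'\ge\tfrac34\bar x_j^\circ+\tfrac18,\qquad
s_j'\ge\tfrac34\bar s_j^\circ+\tfrac18,\qquad
x_j's_j'\ge\tfrac34\cdot\tfrac18\cdot6>\tfrac12 .
\]
The left side of~\eqref{eq:mass} is nonnegative and the gap is convex on $\Gg$. Hence
$\dotp{\bar x}{\bar s}\le72N+2N/\Theta\le73N$. Using convexity once more,
\[
\dotp{x'}{s'}\le\tfrac34\cdot73N+\tfrac14\cdot256N\le128N .
\]
This shows that $(x',s')\in\Nn(1/2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:cost}

Set $k:=\sqrt N\log N$. There are $O(k)$ iterations, and each needs $O(N)$ operations
outside Step~2. It remains to implement Step~2.

\paragraph{Step 1: reduction to the marked coordinates}
Write the second component of $\Rr_\one(r)$ as $\sigma(r)=\sigma(0)+Sr$, with
$S\in\RR^{N\times N}$. When a coordinate is marked, we compute the corresponding column
of $S$ by one back-solve and store it. The block $S_{BB}$ is thus always available.

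Let $D:=\diag(w-\one)$, which vanishes outside $B$. We use the same letter for its
restriction to $B$. The pair $(x,s)=\Rr_w(r)$ equals $\Rr_\one(r-Ds)$, so that
\begin{equation}\label{eq:small}
(I+S_{BB}D)\,s_B=\sigma(r)_B .
\end{equation}
Conversely, if $s_B$ solves~\eqref{eq:small}, then $\Rr_\one(r-Ds_B)$ has $s_B$ as the
$B$-part of its second component, and hence equals $\Rr_w(r)$. So~\eqref{eq:small} has
exactly one solution, and its matrix is invertible for all positive $w_B$. Step~2
therefore costs two back-solves and one system of order $|B|=O(k)$. The total number of
back-solves is $O(k)$.

\paragraph{Step 2: lazy weights}
We keep a vector $\bar\ell$ with $\norm{\bar\ell-\ell}_\infty\le1$ and choose
\[
\log w_j=\operatorname{sign}(\bar\ell_j)\max(|\bar\ell_j|-1,0).
\]
This choice meets the requirements of the scheme. The iterations are grouped into
epochs. At the start of an epoch we set $\bar\ell=\ell$. Within it, we reset
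$\bar\ell_j=\ell_j$ whenever the two differ by more than $1$, and record $j$ in a set
$J$. If this makes $|J|>\nu$, where $\nu$ is a parameter, we start a new epoch with
$J=\emptyset$ before solving~\eqref{eq:small}.

In a completed epoch of $t$ iterations, more than $\nu$ entries of $\ell$ move by more
than $1$. By the Cauchy--Schwarz inequality, this epoch contributes at least $\nu/t$
to~\eqref{eq:stable}. If the completed epochs have lengths $t_1,\dots,t_E$, then
\[
E^2\le\Bigl(\sum_it_i\Bigr)\Bigl(\sum_i\frac1{t_i}\Bigr)=O(k^2/\nu).
\]

\paragraph{Step 3: the small systems}
Let $D^0$ be the value of $D$ at the start of the epoch, and set
$C:=I+S_{BB}D^0$. At that moment we compute $C^{-1}$ and $Y:=C^{-1}S_{BB}$, in
$O(k^{2.4})$ operations. A coordinate marked during the epoch has $D^0_{jj}=0$. It
extends $C$ to a block triangular matrix with a unit diagonal entry, so $C^{-1}$ and
$Y$ are extended in $O(k^2)$ operations. Finally,
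\[
I+S_{BB}D=C\bigl(I+Y(D-D^0)\bigr),
\]
and the second factor differs from the identity only in the columns indexed by $J$.
Thus~\eqref{eq:small} is solved in $O(k^2+\nu^{2.4})$ operations.

The total cost of the small systems is
\[
O\bigl(k^3+k\,\nu^{2.4}+(1+k/\sqrt\nu)\,k^{2.4}\bigr),
\]
which is $O(k^3)$ for $\nu=k^{5/6}$. With the exponent $3$ in place of $2.4$, the
choice $\nu=k^{6/7}$ gives $O(k^{25/7})$. \qed

\section{The matrix-free setting}\label{sec:free}

Theorem~\ref{thm:main} does not depend on how the factorization is carried out. We now
apply it to matrices that are accessed only through products with vectors.

\subsection{Linear programming}

Consider $\min\{\dotp cx:Ax=y,\ x\ge0\}$, where $A\in\RR^{m\times N}$ has full row
rank. The corresponding space is
\begin{equation}\label{eq:lp}
\Gg=\{(x,s):\ Ax=y,\ \ s=c-A^\top\beta\text{ for some }\beta\in\RR^m\}.
\end{equation}
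It has dimension $N$, and~\eqref{eq:mono} holds with equality. Convex quadratic programs
lead in the same way to spaces
\begin{equation}\label{eq:lcp}
\Gg=\{(x,s):\ s=Qx+c\},\qquad Q+Q^\top\succeq0 .
\end{equation}

\begin{thm}[Matrix-free linear programming]\label{thm:lp}
Suppose that a product with $A$ or $A^\top$ in~\eqref{eq:lp}, or with $Q$ or $Q^\top$
in~\eqref{eq:lcp}, costs at most $T\ge N$ operations. Let $0<\epsilon\le1/2$. From a
pair in $\Nn(\mu)$, a randomized algorithm computes almost surely a positive pair of
$\Gg$ with gap at most $\epsilon N\mu$. The number of operations is
\[
\tO\bigl(\sqrt{mN}\,T\log(1/\epsilon)\bigr)\ \text{ for~\eqref{eq:lp}},\qquad
\tO\bigl(NT\log(1/\epsilon)\bigr)\ \text{ for~\eqref{eq:lcp}}.
\]
\end{thm}

For a sparse matrix without zero columns, $T=O(\nnz(A))$. If $T=\tO(N)$, both bounds
are at most $\tO(N^2\log(1/\epsilon))$. For comparison, conjugate gradients take
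$O(NT)$ operations in the worst case on a single system of order $N$.

\begin{rem}[Starting point]
As for interior point methods, a starting pair can always be arranged. The self-dual
embedding~\cite{YTM} turns any linear program into a problem~\eqref{eq:lcp} with
$(\one,\one)\in\Nn(1)$. Its matrix $Q$ is skew-symmetric, and consists of $O(1)$ copies
of $\pm A$ and $\pm A^\top$ with $O(1)$ additional rows and columns.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:lp}}\label{sec:krylov}

We use the following result on structured matrices. An invertible block Hankel matrix
with $k\times k$ blocks, each of order $k$, can be preprocessed in $\tO(k^4)$
operations, after which its inverse is applied to a vector in $\tO(k^3)$ operations.
This follows from the inversion formula of~\cite{LCC}, the computation of matrix Pad\'e
approximants in~\cite{GJV}, and fast polynomial multiplication; see~\cite{EGGSV}. The
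next lemma is the block projection method of~\cite{EGGSV}. We include a short proof for
the positive definite case.

\begin{lem}[Block Krylov factorization]\label{lem:krylov}
Let $K$ be symmetric positive definite of order $n$, and let a product with $K$ cost
$T\ge n$ operations. After a randomized preprocessing with $\tO(nT)$ operations, which
succeeds almost surely, each product with $K^{-1}$ costs $\tO(\sqrt n\,T)$ operations.
\end{lem}

\begin{proof}
After padding $K$ with an identity block, we may assume $n=k^2$. Let
$V\in\RR^{n\times k}$ be a stack of $k$ copies of $I_k$. Draw
$\delta_1,\dots,\delta_k$ independently and uniformly in $[1,2]$, and set
\[
\Delta:=\diag(\delta_1I_k,\dots,\delta_kI_k),\qquad P:=\Delta K\Delta,\qquad
Z:=[V,PV,\dots,P^{k-1}V].
\]
We claim that $\det Z$ is a nonzero polynomial in $\delta$. For $1\le i\le k$, let $P_i$
and $V_i$ be the restrictions of $P$ and $V$ to the first $i$ blocks, and let
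$Z_i:=[V_i,P_iV_i,\dots,P_i^{i-1}V_i]$. Then $Z_1=I_k$. For $i\ge2$, setting
$\delta_i=0$ gives
\[
Z_i=\begin{pmatrix}V_{i-1}&P_{i-1}Z_{i-1}\\ I_k&0\end{pmatrix},
\qquad\det Z_i=\pm\det P_{i-1}\,\det Z_{i-1}.
\]
The polynomial $\det P_{i-1}$ is nonzero because $K$ is positive definite, so the claim
follows by induction. Hence $Z$ is almost surely invertible, and then
\[
K^{-1}=\Delta Z\,(Z^\top PZ)^{-1}Z^\top\Delta .
\]
The matrix $Z^\top PZ$ is block Hankel, with blocks $V^\top P^iV$ for $1\le i\le2k-1$.
Computing them takes $O(k^2)$ products with $K$ and $V^\top$, that is, $O(nT)$
operations. Its preprocessing takes $\tO(n^2)$ operations. A product with $Z^\top$, or
with $Z$ by Horner's rule, costs $O(kT)$. The inverse in the middle costs
$\tO(n^{3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Write $W=\diag(w)$. For~\eqref{eq:lp}, evaluating $\Rr_w(r)$ amounts to solving
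$AWA^\top\beta=y-A(r-Wc)$. By Lemma~\ref{lem:krylov} and Theorem~\ref{thm:main}, one
halving of $\mu$ costs
\[
\tO\bigl(mT+\sqrt N\sqrt m\,T+N^{3/2}\bigr)=\tO(\sqrt{mN}\,T).
\]
For~\eqref{eq:lcp}, the system is $(I+WQ)x=r-Wc$, which is invertible. We apply the
lemma to $K=(I+WQ)^\top(I+WQ)$, and one halving costs $\tO(NT)$. In both cases,
$O(\log(1/\epsilon))$ halvings suffice.
\end{proof}

\section{Sparse regularization and total variation}\label{sec:sparse}

\subsection{General operators}

We return to~\eqref{eq:main}, with groups whose size is bounded by a constant. We assume
that $\ker A\cap\ker L=\{0\}$, and that $A$ has full row rank if $\lambda=0$. The
relevant matrix is
\begin{equation}\label{eq:saddle}
\begin{pmatrix}L^\top\Omega L&-A^\top\\ A&\lambda I\end{pmatrix},
\end{equation}
where $\Omega$ is positive definite and block diagonal, with one block per group. Our
assumptions make it invertible. For $\lambda>0$, eliminating the second block of
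unknowns gives the VarPro matrix~\eqref{eq:varpro}.

\begin{thm}\label{thm:sparse}
Let $U>0$ be an upper bound on $\min\Phi$, and let $0<\epsilon\le1/2$. A deterministic
algorithm returns $u$ with $\Phi(u)\le\min\Phi+\epsilon U$. It uses $O(\log(p/\epsilon))$
factorizations of matrices~\eqref{eq:saddle}, $\tO(\sqrt p)$ back-solves and products
with $L$ and $L^\top$, and $\tO(p^{3/2})$ further operations.
\end{thm}

No starting point is needed, and for $\lambda>0$ and $y\ne0$ one can take $U=\Phi(0)$.
For groups of size at least two, the algorithm uses a table of $\tO(1)$ real constants.
They depend only on the group size and on $\epsilon$, and we regard them as precomputed.

\begin{cor}[Fast operators]\label{cor:fast}
If $m,p=O(n)$ and products with $A$, $L$ and their transposes cost $\tO(n)$, then such a
point $u$ is computed almost surely in $\tO(n^2)$ operations.
\end{cor}

\begin{proof}
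Apply Lemma~\ref{lem:krylov} to the normal equations of~\eqref{eq:saddle}.
\end{proof}

This covers partial Fourier measurements, convolutions with arbitrary kernels and wavelet
dictionaries, however correlated their columns are.

\subsection{Total variation for image processing}

\begin{cor}[Total variation]\label{cor:tv}
Let $u$ be an image on a square grid of $n$ pixels, with a bounded number of channels. Let
$\norm{Lu}_{1,2}$ be its anisotropic, isotropic or vectorial total variation, and let
$\lambda>0$. Suppose that $A$ is the identity, a mask, or a convolution with a kernel of
bounded support. Then the accuracy of Theorem~\ref{thm:sparse} is reached deterministically
in $\tO(n^{3/2})$ operations.
\end{cor}

\begin{proof}
The matrix~\eqref{eq:varpro} is positive definite and couples only pixels at bounded
distance. Nested dissection~\cite{George} factorizes it in $O(n^{3/2})$ operations, and a
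back-solve costs $O(n\log n)$.
\end{proof}

Up to logarithms, the whole non-smooth problem thus costs as much as the one Cholesky
factorization that ADMM computes before its first iteration.

\subsection{Proof of Theorem~\ref{thm:sparse}}

\paragraph{Step 1: a polyhedral regularizer}
We construct block diagonal matrices $E$ and $F$, with one block of size
$O(\log(1/\epsilon))$ per group, such that $E$ has full row rank, $E\one=0$, $F$ is
injective, and
\begin{equation}\label{eq:poly}
(1-\epsilon/4)\norm z_{1,2}\le\min\{\dotp{\one}{x}:x\ge0,\ Ex=Fz\}\le\norm z_{1,2}.
\end{equation}
For a group of size one, take $E=(1,-1)$ and $F=1$.

For a larger group, let $\mathbb B$ be its Euclidean unit ball. By Ben-Tal and
Nemirovski~\cite{BTN}, there are a polyhedron $\mathcal P$, defined by
$O(\log(1/\epsilon))$ inequalities, and a linear map $\pi$ such that
$(1-\epsilon/4)\mathbb B\subset\pi(\mathcal P)\subset\mathbb B$. The map $\pi$ vanishes on
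the recession cone of $\mathcal P$. We can therefore make $\mathcal P$ bounded, by removing
its lineality space and adding one inequality that keeps all the vertices. We also restrict
it to its affine hull.

Now replace $\mathcal P$ by $\mathcal P\times\mathcal P$, and $\pi$ by
$(\beta,\beta')\mapsto(\pi\beta-\pi\beta')/2$. The two inclusions still hold, and the
analytic center is mapped to $0$. Taking this center as the origin, we can write
$\mathcal P=\{\beta:E^\top\beta\le\one\}$. The optimality condition of the center reads
$E\one=0$, and $E$ has full row rank because $\mathcal P$ is bounded. Set $F=\pi^\top$,
which is injective because $\pi$ is onto. By linear programming duality, the minimum
in~\eqref{eq:poly} is the support function of $\pi(\mathcal P)$, which
proves~\eqref{eq:poly}.

\paragraph{Step 2: the complementarity problem}
Let $f(u)$ denote the second term of~\eqref{eq:main}. We solve
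\begin{equation}\label{eq:qp}
\min_{x\ge0,\,u}\ \bigl\{\dotp{\one}{x}+f(u):\ Ex=FLu\bigr\},
\end{equation}
where $x\in\RR^N$ and $N=O(p\log(1/\epsilon))$. Its optimal value is at most $\min\Phi$.
Let $\Gg$ be the set of pairs $(x,s)$ for which there exist $u,\beta,\rho$ with
\begin{equation}\label{eq:kkt}
s=\one-E^\top\beta,\qquad Ex=FLu,\qquad L^\top F^\top\beta=A^\top\rho,\qquad
Au+\lambda\rho=y .
\end{equation}
For two solutions of~\eqref{eq:kkt},
\[
\dotp{x-x'}{s-s'}=-\dotp{A(u-u')}{\rho-\rho'}=\lambda\norm{\rho-\rho'}^2\ge0,
\]
so $\Gg$ is monotone. Adding the equation $x+Ws=r$ and eliminating $x$, $s$ and $\beta$
leaves a system for $(u,\rho)$ with the matrix~\eqref{eq:saddle}, where
\[
\Omega=F^\top(EWE^\top)^{-1}F .
\]
This system is solvable for every $r$, so $\Gg$ has dimension $N$. An evaluation of $\Rr_w$
costs one back-solve, two products with $L$ or $L^\top$, and $\tO(p)$ operations. It also
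returns $u$.

\paragraph{Step 3: the starting pair}
Take $w=8U\one$ and $(x,s)=\Rr_w(2w)$. We can write $x=8U(\one+\zeta)$ and $s=\one-\zeta$,
with $\zeta=E^\top\beta$. Then~\eqref{eq:kkt} says that $(x,u)$ minimizes
\[
f(u)+\frac{\norm{x-w}^2}{16U}\qquad\text{subject to }Ex=FLu .
\]
Let $(x^*,u^*)$ solve~\eqref{eq:qp}. Since $E\one=0$, the point $(x^*+w,u^*)$ satisfies this
constraint. Since $\norm{x^*}\le\dotp{\one}{x^*}\le U$, we get
\[
4U\norm\zeta^2\le f(u^*)+\frac{\norm{x^*}^2}{16U}\le f(u^*)+\dotp{\one}{x^*}\le U .
\]
Hence $\norm\zeta_\infty\le1/2$ and $x_js_j\in[6U,8U]$. This shows that $(x,s)\in\Nn(6U)$.

\paragraph{Step 4: conclusion}
After $O(\log(N/\epsilon))$ applications of Theorem~\ref{thm:main}, we have a positive pair
$(x,s)\in\Gg$ with $\dotp xs\le\epsilon U/4$. One more back-solve recovers its $u$. By
convexity, $f(u^*)\ge f(u)-\dotp{\rho}{A(u^*-u)}$, and~\eqref{eq:kkt} then gives
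\[
\dotp{\one}{x^*}+f(u^*)\ge\dotp{\one}{x}+f(u)+\dotp s{x^*-x}
\ge\dotp{\one}{x}+f(u)-\epsilon U/4 .
\]
With~\eqref{eq:poly}, this yields $(1-\epsilon/4)\Phi(u)\le\min\Phi+\epsilon U/4$. Since
$\min\Phi\le U$, we conclude that $\Phi(u)\le\min\Phi+\epsilon U$. \qed

\section*{Conclusion}

A guarantee that is free of conditioning does not require frequent refactorization. One
factorization per halving of the gap is enough, and only $O(\sqrt N\log N)$ of its weights
ever need a correction. For matrices with fast products, this brings the arithmetic cost of
linear programming and of sparse regularization down to that of conjugate gradients, up to
logarithms.

Some questions remain open. The block Krylov solver is not numerically stable, so
Theorem~\ref{thm:lp} and Corollary~\ref{cor:fast} do not give the corresponding bounds in
bit complexity. Our constants are far from sharp, and we have not tested the scheme
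numerically. Finally, the scheme uses the linear systems of VarPro but a different outer
iteration, so it does not provide a rate for the quasi-Newton solver of~\cite{PP}.

\end{document}
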